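\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\qp}{\mathbf{Q}_p}
\newcommand{\zp}{\mathbf{Z}_p}
\newcommand{\cp}{\mathbf{C}_p}
\newcommand{\qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\fpbar}{\overline{\mathbf{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\rbar}{\overline{r}}

\begin{document}

\title{The components of generic crystalline deformation rings for $GL_2(\mathbf{Q}_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every weight, the irreducible components of the crystalline deformation ring of a non-split, very generic, two-dimensional mod $p$ representation of the Galois group of $\qp$, for $p \geq 11$. The components are indexed by a fibre of a tower of double covers of the projective line, and their multiplicities are the ramification indices. In particular every multiplicity is a power of two, and for a general Frobenius eigenvalue every component is formally smooth.
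\end{abstract}

\maketitle

\section{Introduction}

The irreducible components of Kisin's crystalline deformation rings are the basic local objects in modularity lifting. For two-dimensional representations of the Galois group of $\qp$, the Breuil--M\'ezard formula gives the sum $\mu_k$ of the multiplicities of the components in weight $k$. It does not say how many components there are, or what they look like. Rozensztajn \cite{Roz} bounded the complexity of the generic fibre and gave an algorithm to compute it in a given weight. Liu--Truong--Xiao--Zhao \cite{LTXZ1,LTXZ2} found the slopes of the components when the residual representation is reducible and very generic, by proving the ghost conjecture of Bergdall--Pollack \cite{BP} in that case. They conjectured that most components have multiplicity one \cite[Remark 1.8]{LTXZ2}. For wildly ramified crystabelline types, An \cite{An} proved that every component is formally smooth. In the crystalline case, the problem of counting the components is posed by Bao--Bergdall--Levin \cite[\S1.1]{BBL}, who have the best result to date. For non-split very generic representations, they use the slopes that occur only once to produce at least roughly $(1-2/p)\mu_k$ formally smooth components, and they ask whether the proportion tends to $1$. In this article we determine all of the components for the same residual representations.

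The result is as follows (Theorem \ref{theorem_main}). Let $p \geq 11$, $2 \leq a \leq p-5$ and $k \equiv a+2b+2 \pmod{p-1}$. For $\lambda \in \fpbar^\times$, let $R^k_\lambda$ be the crystalline deformation ring of weight $k$ and fixed determinant of the non-split extension
\[
\rbar_\lambda = \begin{pmatrix} \omega^{a+b+1}\,\mathrm{unr}(\lambda^{-1}) & * \\ 0 & \omega^{b}\,\mathrm{unr}(\lambda) \end{pmatrix}.
\]
We construct, by a finite recursion which does not involve $\lambda$, a disjoint union $\Gamma_k$ of projective lines and a morphism $f_k : \Gamma_k \rightarrow \mathbf{P}^1$ of degree $\mu_k$. On each line, $f_k$ is a composite of maps of degree at most two. The geometric components of $R^k_\lambda$ correspond to the points of $f_k^{-1}(\lambda)$. The normalisation of each component is a power series ring in one variable, and its multiplicity is the ramification index of $f_k$. It follows that every multiplicity is a power of two, and that in a given weight there are exactly $\mu_k$ components, all formally smooth, for all but finitely many $\lambda$. If $[\mathbf{F}_p(\lambda) : \mathbf{F}_p]$ is not a power of two, then this holds in every weight at once. We do not treat semisimple or non-generic residual representations, or primes $p<11$.

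The difficulty is to separate components with the same slope, and we do so by letting the weight vary $p$-adically. By \cite{LTXZ1}, a slope is repeated at a point $w$ of weight space only when $w$ is close to a classical weight $w_j$ that carries many Steinberg forms. Let $t$ be a suitably normalised $U_p$-eigenvalue. We show that near $w_j$ the function $(t-t^{-1})/(w-w_j)$ is almost constant on the branches of the spectral curve. A cluster of eigenvalues at $w$ is therefore obtained, by solving quadratic equations, from smaller clusters at other weights, and we can argue by induction. The choice of function follows the known interpretation of the $\mathcal{L}$-invariant as a coordinate on a blow-up at a Steinberg point (cf. \cite{CGY}). The relation between the polygons $\Delta_j$ below and the slopes of $\mathcal{L}$-invariants was studied by An \cite{AnL}.

The article is arranged as follows. Section \ref{section_recall} collects the results that we need on deformation rings and on the ghost series. Section \ref{section_definitions} introduces patterns, which record the position of a cluster of eigenvalues as a function of $\lambda$. Section \ref{section_construction} constructs a pattern for every slope, and Section \ref{section_components} deduces the theorem.

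\subsection{Conventions and notation}
Throughout, $p \geq 11$ and $2 \leq a \leq p-5$. We write $\chi$ for the cyclotomic character, which has Hodge--Tate weight $1$, and $\omega$ for both its reduction and the Teichm\"uller character. The unramified character $\mathrm{unr}(\lambda)$ sends arithmetic Frobenius to $\lambda$. The letter $\OO$ denotes the ring of integers of a sufficiently large finite extension of $\qp$, with uniformizer $\varpi$ and residue field $\mathbf{F}$. Valuations are normalised by $v(p)=1$, and $y^+ = \max(y,0)$.

We fix a compatible system of roots $p^\rho$, $\rho \in \mathbf{Q}$. Let $\KK \subset \qpbar$ be the smallest extension of $\qp$ that contains them and is closed under square roots. Its value group is $\mathbf{Q}$ and its residue field is $\kk = \bigcup_n \mathbf{F}_{p^{2^n}}$. The letter $C$ denotes a complete algebraically closed extension of $\cp$, with ring of integers $\OO_C$ and residue field $\widetilde{C}$.

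The \emph{roots} of an entire series $1+c_1T+\cdots$ shall mean its reciprocal zeros, indexed by $1,2,\ldots$ in order of increasing valuation. Vertices of Newton polygons are identified with their abscissae. A \emph{segment} is the set of integers $(n,n']$ between two consecutive vertices; it indexes the roots of one slope.

\section{Deformation rings and the ghost series}
\label{section_recall}

\subsection{The deformation rings}
Let $k \geq 2$ with $k \equiv a+2b+2 \pmod{p-1}$, and let $\lambda \in \mathbf{F}^\times$. We write $R^k_\lambda$ for the reduced $\OO$-flat quotient of the universal deformation ring of $\rbar_\lambda$ that classifies crystalline lifts with Hodge--Tate weights $\{0,k-1\}$ and determinant $\chi^{k-1}$. Its generic fibre is smooth of dimension one \cite{Kis08}. There is a function $a_p \in R^k_\lambda[1/p]$ such that Frobenius on $D_{\mathrm{cris}}$ of the dual of a lift has characteristic polynomial $X^2-a_pX+p^{k-1}$. Nothing is lost by these normalisations: an unramified twist does not change the ring, and letting the determinant vary adds one power series variable.

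Let $\sigma = \mathrm{Sym}^a \otimes \det^b$, and let $\mu_k$ be the Jordan--H\"older multiplicity of $\sigma$ in $\mathrm{Sym}^{k-2}\mathbf{F}_p^2$. The \emph{multiplicity} of an irreducible component $\mathrm{Spec}\, Z$ of $\mathrm{Spec}\,R^k_\lambda$ is the Hilbert--Samuel multiplicity of $Z/\varpi$.

\begin{theorem}[Kisin, Pa\v{s}k\=unas]
\label{theorem_BM}
The multiplicities of the components of $R^k_\lambda$ add up to $\mu_k$.
\end{theorem}
\begin{proof}
This is the Breuil--M\'ezard formula \cite{Kis09,Pas}.
\end{proof}

\subsection{Abstract overconvergent forms}
A \emph{primitive module} is a projective envelope of $\sigma$ over $\OO[[GL_2(\zp)]]$ whose action extends to $GL_2(\qp)$, subject to the conditions on the centre in \cite[Definition 2.2]{LTXZ2}. We shall assume that the scalar matrix $p$ acts trivially. The weight space is the disc $\mathcal{W} = \{v(w)>0\}$, and an integer weight $\kappa$ is the point $w(\kappa) = \exp(p(\kappa-2))-1$. For each $\tau \in \mathbf{Z}/(p-1)$, a primitive module has a family of spaces of overconvergent forms with character $\omega^{b-\tau}\times\omega^{a+b+\tau}$. We write
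\[
F^{(\tau)}(w,T) \in \OO[[w,T]]
\]
for the characteristic power series of $U_p$ on this family. In an integer weight $\kappa \geq 2$ there is a subspace of classical forms of Iwahori level. If $\kappa \equiv a+2\tau+2 \pmod{p-1}$, then there is also a space of spherical forms, with an operator $T_p$. Unless specified otherwise we take $\tau=b$.

\begin{lemma}
\label{lemma_dimensions}
The weights $\kappa \equiv a+2b+2 \pmod{p-1}$ in which the classical space is non-zero form a progression $k_1<k_2<\cdots$ with difference $p-1$, and the classical space in weight $k_j$ has dimension $2j$. The spherical space has dimension $d_j = \mu_{k_j}$. The sequence $d_j$ is non-decreasing and takes each positive integer value at least $\min(a+2,p-1-a) \geq 4$ times. One has $d_1=1$ only if $\tau=0$.
\end{lemma}
\begin{proof}
See the dimension formulas in \cite[\S4]{LTXZ1}.
\end{proof}

We put $w_j = w(k_j)$, $\pi_j = p^{(k_j-2)/2}$ and $N_j = j-d_j$. Thus $N_1 \geq 0$ and $N_j \geq 1$ for $j \geq 2$. The $w_j$ lie in $p\zp$, and
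\begin{equation}
\label{equation_distance}
v(w_i-w_j) = 1+v(i-j) \leq |i-j| \qquad (i \neq j).
\end{equation}

\begin{lemma}
\label{lemma_classical}
The following statements hold for every primitive module.
\begin{enumerate}
\item On the classical space of weight $k_j$, the Atkin--Lehner operator $\mathrm{AL}$ is diagonalisable with eigenvalues $\pi_j$ and $-\pi_j$, each of multiplicity $j$, and $U_p+\mathrm{AL}$ has rank at most $d_j$. The characteristic polynomial of $U_p$ on this space is
\[
(X^2-\pi_j^2)^{N_j}\det(X^2-T_pX+p^{k_j-1}).
\]
\item For all $\tau$ and all $\kappa \geq 2$,
\[
F^{(\tau)}(w(\kappa),T) = F^{\mathrm{cl}}(T)\, F^{(\tau+1-\kappa)}(w(2-\kappa),p^{\kappa-1}T),
\]
where $F^{\mathrm{cl}}(T)$ is $\det(1-TU_p)$ on the classical space. The slopes of $F^{\mathrm{cl}}$ are at most $\kappa-1$, and they are less than $\kappa-1$ unless $\tau \equiv \kappa-2-a$.
\item The series $F^{(\tau)}(w,T)$ has exactly one unit root if $\tau=0$, and none otherwise.
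\end{enumerate}
\end{lemma}
\begin{proof}
These are the properties of $p$-stabilisation, of the theta map and of the Atkin--Lehner involution in \cite[\S\S2--3]{LTXZ2}; see also \cite[\S\S3--4]{LTXZ1}.
\end{proof}

\subsection{The ghost series}
The \emph{ghost series} is $G(w,T) = \sum_{n\geq 0} g_n(w)T^n$, where
\[
g_n(w) = \prod_{i \geq 1}(w-w_i)^{m_n(i)}, \qquad m_n(i) = (N_i-|n-i|)^+ .
\]
We write $\mathrm{NP}(w)$ for its Newton polygon at $w$. Put $e_n(i) = m_n(i)-m_{n-1}(i)$ and
\[
\gamma_n = g_n/g_{n-1} = \prod_i (w-w_i)^{e_n(i)}.
\]
We say that $i$ has a \emph{kink} at each of the integers $i-N_i = d_i$ and $i+N_i$. Then $e_{n+1}(i)-e_n(i)$ is the number of kinks of $i$ at $n$, minus $2$ if $n=i$.

Suppose that $N_j \geq 1$. For $|\ell| \leq N_j$ put
\[
\Delta'_{j,\ell} = \sum_{i \neq j} m_{j+\ell}(i)\,v(w_j-w_i) - \ell\, v(\pi_j).
\]
Let $\Delta_j$ be the lower convex hull of the points $(\ell,\Delta'_{j,\ell})$. For $1 \leq \ell \leq N_j$, let $\delta_{j,\ell}$ be its slope on $[\ell-1,\ell]$. We put $\delta_{j,\ell}=\infty$ for $\ell>N_j$. If $L \in [1,N_j]$ is maximal such that $v(w-w_j) \geq \delta_{j,L}$, then the open interval $(j-L,j+L)$ is called the \emph{near-Steinberg range} of $j$ at $w$. If there is no such $L$, then the range is empty.

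\begin{theorem}[Liu--Truong--Xiao--Zhao]
\label{theorem_ghost}
Let $w \in \mathcal{W}(\cp)$.
\begin{enumerate}
\item For every primitive module, the Newton polygon of $F^{(b)}(w,T)$ is $\mathrm{NP}(w)$.
\item One has $\Delta'_{j,\ell} = \Delta'_{j,-\ell}$.
\item An integer is a vertex of $\mathrm{NP}(w)$ if and only if it lies in no near-Steinberg range at $w$. Any two of these ranges are either disjoint or nested.
\end{enumerate}
\end{theorem}
\begin{proof}
The first statement is \cite[Theorem 1.6]{LTXZ2}, the second is the ghost duality of \cite[\S4]{LTXZ1}, and the third is \cite[Theorem 5.19]{LTXZ1}.
\end{proof}

By the third statement, every segment of length at least two has the form $(j-L,j+L]$, where $(j-L,j+L)$ is the near-Steinberg range of $j$. We call $j$ the \emph{centre} of the segment.

\subsection{The Pa\v{s}k\=unas module}

\begin{theorem}
\label{theorem_paskunas}
For each $\lambda \in \mathbf{F}^\times$ there is a representation $\widetilde{H}_\lambda$ of $GL_2(\qp)$ over $\OO[[x]]$, finite projective over $\OO[[x]][[GL_2(\zp)]]$, with the following properties.
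\begin{itemize}
\item Its specialisation at any $x_0 \in \qpbar$ with $v(x_0)>0$ is a primitive module.
\item Let $\kappa \geq 2$ with $\kappa \equiv a+2\tau+2 \pmod{p-1}$. The spherical forms of weight $\kappa$ are a finite free $\OO[[x]]$-module. The crystalline deformation ring of $\rbar_\lambda \otimes \omega^{\tau-b}$ of weight $\kappa$ and determinant $\chi^{\kappa-1}$ is an $\OO[[x]]$-algebra which acts faithfully on this module, and $T_p$ acts as $a_p$.
\end{itemize}
\end{theorem}
\begin{proof}
The module is the projective envelope of \cite{Pas}, twisted by the universal character of $1+p\zp$. Faithfulness is proved in \cite[\S6]{Pas}. For the variable $x$ and the action of $T_p$ see \cite{CEGGPS,HP}. The results are put in the present language in \cite[\S7]{LTXZ2}; see also \cite[\S5.3]{BBL}.
\end{proof}

The overconvergent forms are defined over $\OO[[x]]$ compatibly with specialisation. We write $F_\lambda \in \OO[[x,w,T]]$ for the series $F^{(b)}$ of $\widetilde{H}_\lambda$.

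\subsection{Functions on a disc with holes}

\begin{lemma}
\label{lemma_holes}
Let $\Omega$ be the complement in the disc $\{v(w-c)>r\}$ of finitely many subdiscs $\{v(w-c_i) \geq \eta_i\}$, where $c,c_i \in \cp$. Let $f$ be an analytic function on $\Omega$ with coefficients in $C$.
\begin{enumerate}
\item If $v(f) \geq 0$ on $\Omega(\cp)$, then $v(f)\geq 0$ on $\Omega(C)$, and for all $w,w' \in \Omega(C)$
\[
v(f(w)-f(w')) \geq \min_i \{v(w-w')-r,\ \eta_i-v(w-c_i),\ \eta_i-v(w'-c_i)\} > 0 .
\]
In particular the reduction of $f$ is constant.
\item Let $L \geq 0$. Suppose that $c \in \Omega$ and that $v(f(w)) \geq -L(v(w-c)-r)$ for all $w \neq c$ in $\Omega(\cp)$. Then $v(f(w)) \geq 0$ whenever $v(w-c_i) < \eta_i - L(v(c_i-c)-r)$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that the subdiscs are disjoint. Consider the Mittag-Leffler decomposition $f = f_0+\sum_i f_i$ (cf. \cite[\S2.2]{FvdP}). Here $f_0$ is the power series part of the Laurent expansion of $f$ on a thin annulus at the outer boundary, and $f_i$ is the principal part of the expansion on a thin annulus around the $i$-th subdisc. The Gauss valuation on a circle of rational radius is attained at a $\cp$-point. Hence if $\liminf v(f) \geq y_0$ at the outer boundary and $\liminf v(f) \geq y_i$ at the $i$-th boundary, both computed on $\cp$-points, then
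\[
v(f_0(w)) \geq y_0, \quad v(f_0(w)-f_0(w')) \geq y_0+v(w-w')-r, \quad v(f_i(w)) \geq y_i+\eta_i-v(w-c_i).
\]
For the first statement take $y_0=y_i=0$. For the second take $y_0=0$ and $y_i = -L(v(c_i-c)-r)$.
\end{proof}

Let $w_\star \in \KK$ and $y \in \mathbf{Q}$. We say that $w \in \KK$ is \emph{generic at distance $y$} from $w_\star$ if
\[
v(w-w_\star) = y \quad \text{and} \quad v(w-w_i) = \min(y,v(w_\star-w_i)) \ \text{ for all } i.
\]
Such points exist, because $\kk$ is infinite and $\zp$ meets only finitely many residue classes of any closed disc.

\section{Patterns: definitions}
\label{section_definitions}

\subsection{Ghost families}

\begin{definition}
A \emph{ghost family} over $C$ is a series $F = 1+\sum_{n\geq 1} c_n(w)T^n \in \OO_C[[w,T]]$ satisfying the following conditions.
\begin{itemize}
\item For all $w \in \mathcal{W}(\cp)$, the Newton polygon of $F(w,T)$ is $\mathrm{NP}(w)$.
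\item For all $j$, as $w \rightarrow w_j$, the roots with index in $(j-N_j,j+N_j]$ consist of $N_j$ roots $\pi_j+O(w-w_j)$ and $N_j$ roots $-\pi_j+O(w-w_j)$.
\end{itemize}
\end{definition}

By Theorem \ref{theorem_ghost}, the locus $V_n$ on which $n$ is a vertex of $\mathrm{NP}(w)$ is the complement in $\mathcal{W}$ of finitely many closed discs. By Lemma \ref{lemma_holes}, the function $c_n/g_n$ has constant non-zero reduction on $V_n$. Hence there are constants $\nu_n \in \widetilde{C}^\times$ with the following property. Whenever $\{n\}$ is a segment of $\mathrm{NP}(w)$, the $n$-th root $\alpha_n(w)$ of $F$ satisfies
\begin{equation}
\label{equation_leading}
\alpha_n(w)/\gamma_n(w) \ \text{ has reduction } \ \nu_n .
\end{equation}

For $n'<n<n''$, the same lemma applied to $c_{n'}^{n''-n}c_{n''}^{n-n'}/c_n^{n''-n'}$ shows that $n$ is a vertex for $F$ at every $C$-point of $V_n$. Therefore, for $n<n'$, the monic polynomial whose zeros are the roots with index in $(n,n']$ has analytic coefficients on $V_n \cap V_{n'}$ (cf. \cite[\S4]{Buz}). We call it a \emph{slope factor}.

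\begin{definition}
\label{definition_parameter}
Fix constants $\zeta_n \in \kk^\times$ and signs $\epsilon_n$ for $n \geq 1$. A ghost family has \emph{parameter} $\Lambda \in \widetilde{C}^\times$ if $\nu_n = \zeta_n\Lambda^{\epsilon_n}$ for all $n$.
\end{definition}

The constants and signs will be chosen in Lemma \ref{lemma_parameter}.

\subsection{Patterns}
For $c \in \KK$ and $\rho \in \mathbf{Q}$, let $\xi(c,\rho)$ be the point of the Berkovich projective line over $C$ attached to the disc $\{v(\alpha-c) \geq \rho\}$. The connected components of its complement are called \emph{directions}. The reduction of $(\alpha-c)/p^\rho$ identifies the set of directions with $\mathbf{P}^1(\widetilde{C})$. We shall use Rouch\'e's theorem in the following form. If two rational functions $\Phi$ and $\Phi'$ have no pole in a direction $E$ at $\xi$, and $v(\Phi-\Phi')>v(\Phi)$ at $\xi$, then they have the same number of zeros in $E$.

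\begin{definition}
A \emph{pattern} is a finite set of pairs $(\xi,f)$ such that the following conditions are satisfied.
\begin{itemize}
\item Each $\xi$ has the form $\xi(c,\rho)$, and $f : \mathbf{P}^1 \rightarrow \mathbf{P}^1$ is a composite of maps of degree one or two defined over $\kk$. We view $f$ as a function on the directions at $\xi$.
\item Call a direction $E$ at $\xi$ a \emph{cell} if $f(E) \neq 0,\infty$. The cells of all the pairs are pairwise disjoint, and none of them contains $0$ or $\infty$.
\end{itemize}
We write $e(E)$ for the ramification index of $f$ at a cell $E$. The pattern has \emph{depth at most $B$} if $\rho-v(\alpha) \leq B$ whenever $\alpha$ lies in a cell at $\xi(c,\rho)$. A finite multiset in $C$ has \emph{type} $\Lambda \in \widetilde{C}^\times$ for the pattern if it is contained in the union of the cells $E$ with $f(E)=\Lambda$, and each such cell contains exactly $e(E)$ of its elements.
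\end{definition}

A pattern is given by data over $\KK$, so it makes sense over every $C$. We say that it lies on a circle $\{v(\alpha)=y\}$ if all its cells do.

\begin{lemma}
\label{lemma_pullback}
Let $u,S \in \KK^\times$ and $\varphi(\alpha) = (\alpha/u-u/\alpha)/S$. Let $\mathcal{Y}$ be a pattern of depth at most $B$ on the circle $\{v=0\}$. Then there is a pattern $\varphi^*\mathcal{Y}$ whose cells are the connected components $E'$ of the preimages of the cells $E$ of $\mathcal{Y}$, and for which
\[
f(E') = f(E), \qquad e(E') = e(E)\deg(E' \rightarrow E).
\]
Moreover the following statements hold.
\begin{itemize}
\item If $v(S) \geq 0$, then $\varphi^*\mathcal{Y}$ lies on the circle $\{v(\alpha/u)=0\}$ and has depth at most $B+v(S)$.
\item If $v(S)<0$, then $\varphi^*\mathcal{Y}$ is the union of two patterns on the circles $\{v(\alpha/u) = \pm v(S)\}$. Each has the same depth as $\mathcal{Y}$, and its cells map isomorphically to those of $\mathcal{Y}$. Every pattern on one of these circles arises from some $\mathcal{Y}$.
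\end{itemize}
\end{lemma}
\begin{proof}
For $(\xi,f) \in \mathcal{Y}$ and $\xi' \in \varphi^{-1}(\xi)$, take the pair $(\xi',f\circ\varphi_{\xi'})$, where $\varphi_{\xi'}$ is the induced map on directions. Since $\KK$ is closed under square roots, $\xi'$ has a centre in $\KK$, and $\varphi_{\xi'}$ is a map of degree one or two over $\kk$. A cell $E$ is an open disc which does not contain $0$, so it contains at most one of the branch points $\pm 2\sqrt{-1}/S$. In suitable coordinates $\varphi$ is the squaring map, and $p$ is odd. Hence $\varphi^{-1}(E)$ is either one disc or two disjoint discs, and these are the directions above $E$. They avoid $\varphi^{-1}(\infty) = \{0,\infty\}$.

The last two statements follow from the properties of $t \mapsto t-t^{-1}$. This map does not increase distances on the circle $\{v(t)=0\}$. On each of $\{v(t)>0\}$ and $\{v(t)<0\}$ it is an isomorphism onto $\{v<0\}$ which preserves $v(t-t')-v(t)$ when $v(t)=v(t')$.
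\end{proof}

\section{Patterns: construction}
\label{section_construction}

\subsection{The neighbourhood of a classical weight}
We fix $j$ with $N_j \geq 1$ and write
\[
s = w-w_j, \qquad \beta = v(s), \qquad \delta_\ell = \delta_{j,\ell}, \qquad \delta'_\ell = \Delta'_{j,\ell}-\Delta'_{j,\ell-1}.
\]
Estimates of the following kind appear in \cite[\S5]{LTXZ1}. We prove the form that we need.

\begin{lemma}
\label{lemma_estimates}
The integers $0$ and $1$ are vertices of $\Delta_j$, and $\delta_\ell \geq 2+\frac32(\ell-1)$ for all $\ell \geq 1$. Let $L \geq 1$ be a vertex of $\Delta_j$ and put $r_L = \delta_L-L/2$, so that $r_L \geq L+\frac12$. If $i \neq j$ lies in $(j-L,j+L)$ or has a kink there, then $v(w_i-w_j) \leq r_L$.
\end{lemma}
\begin{proof}
For $|n-j|<N_j$, let $K_n$ be the sum of $v(w_i-w_j)$ over the kinks at $n$. By Lemma \ref{lemma_dimensions} this sum has at least four terms, and each is at least $1$. Taking second differences and using Theorem \ref{theorem_ghost}(2), we find for both signs that
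\[
2\delta'_1 = K_j, \qquad \delta'_{\ell+1}-\delta'_\ell = K_{j\pm\ell}-2-2v(\ell) \quad (1 \leq \ell<N_j).
\]
Since $2v((L-1)!) \leq (L-1)/2$, it follows for $1 \leq L \leq N_j$ that
\begin{equation}
\label{equation_sum}
\delta'_L \geq \delta'_1+\tfrac32(L-1)+\sum_{\ell=1}^{L-1}(K_{j\pm\ell}-4), \qquad \delta'_1 \geq 2.
\end{equation}
Hence $0$ and $1$ are vertices, $\delta_1=\delta'_1$ and $\delta_2>\delta_1$. If $L$ is the least vertex with $L \geq \ell$, then $\delta_\ell = \delta_L \geq \delta'_L$, which gives the lower bound. This bound is now available for every $j$.

If $|i-j|<L$, then the last assertion follows from \eqref{equation_distance}. If $i$ has a kink at $j\pm\ell$ with $1 \leq \ell<L$, then $K_{j\pm\ell}-4 \geq v(w_i-w_j)-1$, and the assertion follows from \eqref{equation_sum}. For a kink at $j$ it suffices, by \eqref{equation_sum} and the integrality of $2\delta_1$, to show that $v(w_i-w_j)<\delta_1$.

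Consider a point $w$ with $\beta \leq \delta_1$ and $v(w-w_i) \leq \beta+\frac12$ for all $i$. For $i \neq j$ we have
\[
v(w-w_i) \leq v(w_i-w_j)+\tfrac12 < 2+\tfrac32(|i-j|-1),
\]
so the range of $i$ contains none of $j-1$, $j$ and $j+1$. Therefore $j\pm1$ are vertices of $\mathrm{NP}(w)$, and $j$ is a vertex exactly when $\beta<\delta_1$. In terms of the second difference of $v(g_n(w))$ at $n=j$, this says that
\[
\sum_{\text{kinks at } j} v(w-w_i) > 2\beta \iff \beta<\delta_1 .
\]
Take $w$ generic at a distance from $w_j$ that increases to $\delta_1$. We obtain $\sum \min(\delta_1,v(w_i-w_j)) \geq 2\delta_1 = K_j$, so every term of $K_j$ is at most $\delta_1$. If the term of $i$ were equal to $\delta_1$, then a point generic at distance $\delta_1+\frac12$ from $w_i$ would satisfy the inequality on the left with $\beta=\delta_1$. This is a contradiction.
\end{proof}

For a vertex $L \geq 1$ of $\Delta_j$, let $D_L = \{\beta>r_L\}$. Only the finitely many $i$ with $d_i<2j$ affect the indices $n \leq 2j$. For each such $i \neq j$ with $w_i \in D_L$, put $m = v(w_i-w_j)$, so that $m \geq L+1$, and put
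\[
\eta_i(\ell) = 2m^2+m+\sum_{n=1}^{\ell} n(m-n) \qquad (0 \leq \ell \leq L).
\]
We define two discs with holes $\Omega'_L \subset \Omega_L$, both containing $w_j$, by
\[
\Omega_L = D_L \setminus \bigcup_i \{v(w-w_i) \geq \eta_i(L)\}, \qquad
\Omega'_L = D_L \setminus \bigcup_i \{v(w-w_i) \geq \eta_i(L-1)\}.
\]
We shall normalise the roots by the function
\[
u(w) = \pi_j\prod_{i \neq j}\left(\frac{w-w_i}{w_j-w_i}\right)^{e_j(i)},
\]
which is invertible on each $\Omega_L$. When $L=N_j$, the condition $\beta<\delta_{L+1}$ below is understood to be empty.

\begin{lemma}
\label{lemma_slopes}
Let $L \geq 1$ be a vertex of $\Delta_j$, and let $w \in D_L(\cp)$.
\begin{enumerate}
\item If $w \in \Omega_L$ and $\beta<\delta_{L+1}$, then $j-L$ and $j+L$ are vertices of $\mathrm{NP}(w)$.
\item If $j-L$ and $j+L$ are vertices of $\mathrm{NP}(w)$, then the slopes between them are
\[
v(u(w)) \pm (\delta_\ell-\beta)^+, \qquad 1 \leq \ell \leq L.
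\]
\end{enumerate}
\end{lemma}
\begin{proof}
In the first statement, the range of $j$ does not contain $j \pm L$. Suppose that the range of some $i \neq j$ does. If $w_i \in D_L$, then $|i-j| \geq p^{m-1}$, and Lemma \ref{lemma_estimates} gives
\[
v(w-w_i) \geq 2+\tfrac32(11^{m-1}-m+1) \geq 2m^2+m+\tfrac16(m^3-m) \geq \eta_i(L),
\]
which is excluded. If $w_i \notin D_L$, then $v(w-w_i) = v(w_j-w_i)$ throughout $D_L$, so we may move $w$ to a point with $\beta=\delta_L$. There the range of $j$ is $(j-L,j+L)$. Since ranges are nested, it is contained in the range of $i$. Hence $v(w_j-w_i) \geq \delta_{i,|i-j|+L}>|i-j|$, contrary to \eqref{equation_distance}.

For the second statement, Lemma \ref{lemma_estimates} shows that $e_n(i)=e_j(i)$ for $n \in (j-L,j+L]$ whenever $i \neq j$ and $w_i \in D_L$. With Theorem \ref{theorem_ghost}(2) this gives
\[
v(\gamma_{j+\ell}/u) = \delta'_\ell-\beta, \qquad v(\gamma_{j+1-\ell}/u) = \beta-\delta'_\ell \qquad (1 \leq \ell \leq L).
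\]
The result for $w \neq w_j$ follows by taking the convex hull. For $w=w_j$ we have $L=N_j$, and the result is Theorem \ref{theorem_ghost}(2).
\end{proof}

\subsection{The spectral curve near a classical weight}
An \emph{edge} of $\Delta_j$ is an interval $(L_0,L]$ between consecutive vertices $0 \leq L_0<L$. Its slope is $\delta=\delta_L$. Given an edge, we use the coordinates
\[
t = \alpha/u(w), \qquad z = t-t^{-1}, \qquad S = s/p^{\delta}, \qquad Y = z/S .
\]
A point $w \neq w_j$ of $\mathcal{W}(\cp)$ is \emph{admissible} for the edge if
\[
\beta \geq \delta-L/4 \quad\text{and}\quad v(w-w_i) \leq 2\beta^2 \ \text{ for all } i.
\]
If $v(w-w_i)>m = v(w_i-w_j)$, then $\beta=m$. Hence an admissible point satisfies
\begin{equation}
\label{equation_margin}
\eta_i(L-1)-v(w-w_i) \geq m > L
\end{equation}
for every hole of $\Omega'_L$. In particular it lies in $\Omega'_L$.

\begin{proposition}
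\label{proposition_factorisation}
Let $F$ be a ghost family, and put $P_0=1$. For each vertex $L \geq 1$ of $\Delta_j$ there is a Laurent polynomial $P_L = t^{-L}\prod_{\iota=1}^{2L}(t-t_\iota)$, whose coefficients are analytic on $\Omega_L$, with the following properties.
\begin{enumerate}
\item At each $\cp$-point the valuations of the $t_\iota$ are $\pm(\delta_\ell-\beta)^+$ for $1 \leq \ell \leq L$. If $\beta<\delta_{L+1}$, then the $ut_\iota$ are the roots of $F$ with index in $(j-L,j+L]$.
\item As $w \rightarrow w_j$, exactly $L$ of the $t_\iota$ are $1+O(s)$ and the other $L$ are $-1+O(s)$.
\item Let $(L_0,L]$ be an edge, and let $w \neq w_j$ be a point of $\Omega'_L$. Then $2(L-L_0)$ of the $t_\iota$ satisfy $v(Y)=0$. The others satisfy $v(Y)>0$, and they are the zeros of $P_{L_0}$ wherever the latter is defined.
\item For each edge $(L_0,L]$ there is a polynomial $Q_0 \in \OO_C[Y]$, independent of $w$, such that
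\[
v\left(S^{-L}P_L(w,t)-Q_0(Y)\right) \geq L/4
\]
whenever $w$ is admissible and $v(Y) \geq 0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use descending induction on $L$. For $L=N_j$ we take the normalised slope factor. It satisfies (1) by Lemma \ref{lemma_slopes}, and (2) by the definition of a ghost family. Suppose that $P_L$ satisfies (1) and (2). We shall prove (3) and (4) for the edge $(L_0,L]$ and construct $P_{L_0}$.

For each $n$, the elements $z^\ell$ with $\ell \leq n$ and $tz^\ell$ with $\ell<n$ form a basis of the $\mathbf{Z}$-span of $t^{-n},\ldots,t^n$. We can therefore write
\[
P_L = \sum_{\ell=0}^{L} b_\ell z^\ell + t\sum_{\ell=0}^{L-1} b'_\ell z^\ell .
\]
Here $b_\ell$ is an integral combination of the coefficients of the $t^n$ with $|n| \geq \ell$, and $b'_\ell$ of those with $|n| \geq \ell+1$. By (1),
\[
v(b_\ell) \geq -\sum_{n=\ell+1}^{L}(\delta_n-\beta)^+, \qquad v(b'_\ell) \geq -\sum_{n=\ell+2}^{L}(\delta_n-\beta)^+ .
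\]
By (2), near $w_j$ we have $P_L \in (s,t-1)^L(s,t+1)^L \subset (s,z)^L$. Thus $b_\ell$ and $b'_\ell$ vanish to order at least $L-\ell$ at $w_j$, and the functions $q_\ell = b_\ell S^{\ell-L}$ and $q'_\ell = b'_\ell S^{\ell-L}$ are analytic on $\Omega_L$. Since $\delta_n \leq \delta = r_L+L/2$, they satisfy
\[
v(q_\ell) \geq -L(\beta-r_L), \qquad v(q'_\ell) \geq L/2-L(\beta-r_L).
\]
We have $\eta_i(L)-\eta_i(L-1) = L(m-L) \geq L(m-r_L)$. Lemma \ref{lemma_holes}(2) therefore gives
\begin{equation}
\label{equation_bounds}
v(q_\ell) \geq 0, \qquad v(q'_\ell) \geq L/2 \qquad \text{on } \Omega'_L .
\end{equation}
Put $Q = \sum q_\ell Y^\ell$, $Q' = \sum q'_\ell Y^\ell$ and $Q_0 = Q(w_j,Y)$, so that
\[
S^{-L}P_L = Q+tQ'.
\]
Let $w$ be admissible. By Lemma \ref{lemma_holes}(1) and \eqref{equation_margin}, the coefficients of $Q-Q_0$ have valuation at least $\min(\beta-r_L,L) \geq L/4$. If $v(Y) \geq 0$, then $v(t) \geq -(\delta-\beta)^+ \geq -L/4$, so that $v(tQ') \geq L/4$. This proves (4).

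Let $Y_\iota$ be the value of $Y$ at $t_\iota$. We have $b_L = (-1)^L\prod t_\iota$, which has valuation zero. Multiplying $S^{-L}P_L$ by its image under $t \mapsto -t^{-1}$, we obtain
\[
b_L\prod_{\iota=1}^{2L}(Y-Y_\iota) = Q^2+SYQQ'-Q'^2 .
\]
On $\Omega'_L$ we have $v(S)>-L/2$. By \eqref{equation_bounds} and Lemma \ref{lemma_holes}(1), the right hand side has the same reduction as $Q_0^2$ at every point. Hence $v(Y_\iota) \geq 0$ for all $\iota$, and the number of $\iota$ with $v(Y_\iota)>0$ is constant. At a point with $\beta<\delta$ this number is $2L_0$, by (1). Thus the reduction of $Q_0$ vanishes to order exactly $L_0$ at $Y=0$. If $L_0=0$ the proof is complete.

Suppose that $L_0 \geq 1$. Apply Hensel's lemma to the characteristic polynomial of $Y$ on the finite free algebra defined by $P_L=0$. We find that the $t_\iota$ with $v(Y_\iota)>0$ are the zeros of a factor $P^{\mathrm{in}}$ whose coefficients are analytic on $\Omega'_L \setminus\{w_j\}$. These coefficients are bounded near $w_j$, so they extend to $\Omega'_L$. If $\beta>\delta$, then the locus $v(Y)>0$ in the $t$-line consists of a disc around $1$ and a disc around $-1$, and $Y$ is a coordinate on each. By Rouch\'e's theorem each disc contains $L_0$ zeros of $Q+tQ'$. Hence $P^{\mathrm{in}}$ satisfies (2).

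The space $\Omega_{L_0}$ is covered by $\Omega_{L_0} \cap D_L$, which is contained in $\Omega'_L$, and by $\Omega_{L_0} \cap \{\beta<\delta\}$. We define $P_{L_0}$ to be $P^{\mathrm{in}}$ on the first set. On the second we define it to be the normalised slope factor for $(j-L_0,j+L_0]$, which exists by Lemma \ref{lemma_slopes}. Property (1) for $P_L$ shows that the two definitions agree on the overlap. Together with Lemma \ref{lemma_slopes}, it also gives (1) for $P_{L_0}$.
\end{proof}

\subsection{The parameter of the Pa\v{s}k\=unas module}
Let $C_x$ be a completed algebraic closure of the fraction field of $\OO[[x]]$ for the Gauss valuation. It contains $\cp$, and its residue field is an algebraic closure of $\mathbf{F}((x))$. The possibility of deducing the leading terms of the roots of simple slope from the ordinary one was raised in \cite[Remark 1.8]{LTXZ2}.

\begin{lemma}
\label{lemma_parameter}
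The constants and signs in Definition \ref{definition_parameter} can be chosen so that the following statements hold for every $\lambda$.
\begin{itemize}
\item Each specialisation of $F_\lambda$ is a ghost family over $\cp$ with parameter $\lambda$.
\item The series $F_\lambda$ is a ghost family over $C_x$ with a parameter $\Lambda \in \mathbf{F}[[x]]$ such that $\Lambda-\lambda$ is a uniformizer of $\mathbf{F}[[x]]$.
\end{itemize}
\end{lemma}
\begin{proof}
The specialisations have the required Newton polygons by Theorem \ref{theorem_ghost}. So does $F_\lambda$ over $C_x$, because the Gauss valuation of a bounded series is the infimum of the valuations of its values. Lemma \ref{lemma_classical} likewise passes from the specialisations to $\widetilde{H}_\lambda$.

The operator $U_p+\mathrm{AL}$ vanishes on a subspace of dimension at least $j-d_j=N_j$ in each eigenspace of $\mathrm{AL}$. Hence at $w_j$ both $\pi_j$ and $-\pi_j$ are eigenvalues of $U_p$ of geometric multiplicity at least $N_j$. By Lemma \ref{lemma_slopes}, the roots of slope $v(\pi_j)$ are exactly the $2N_j$ roots with index in $(j-N_j,j+N_j]$. So $U_p$ is a scalar on each of the two generalised eigenspaces. These extend to $U_p$-stable direct summands over a neighbourhood of $w_j$, on which $U_p = \pm\pi_j+O(w-w_j)$. Thus all of our series are ghost families.

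Suppose that $N_j \geq 1$. The product of the two zeros of $P_1$ has valuation zero on $\Omega_1$ and equals $-1$ at $w_j$, so its reduction is $-1$ everywhere. At a fixed point generic at distance $\delta_1-\frac14$ from $w_j$, the sets $\{j\}$ and $\{j+1\}$ are segments. It follows that $\nu_j\nu_{j+1}$ is the reduction of $-u^2/\gamma_j\gamma_{j+1}$ at this point. This is an element of $\kk^\times$ which does not depend upon the family.

Let $\Lambda \in \mathbf{F}[[x]]$ be the reduction of the unit root of the series $F^{(0)}$ of $\widetilde{H}_\lambda$. It is the reduction of the negative of the coefficient of $T$, so it is independent of $w$. For $\tau=0$ and $\kappa=a+2$ the spherical forms have rank one. By Theorem \ref{theorem_paskunas} the corresponding deformation ring is $\OO[[x]]$, and $\Lambda$ is the reduction of $a_p$. The lifts that it classifies are ordinary. There is exactly one for each lift of $\mathrm{unr}(\lambda)$ to an unramified character, because the relevant $H^1$ is free of rank one and its formation commutes with reduction. Hence $a_p$ maps the open unit disc bijectively onto the residue disc of $\lambda$, and $\Lambda-\lambda$ is a uniformizer.

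Now fix a large integer $\kappa \equiv b+1 \pmod{p-1}$. Then $b \not\equiv \kappa-2-a$. By Lemma \ref{lemma_classical}(2) and (3), the series $F_\lambda(w(\kappa),T)$ has exactly one root of slope $\kappa-1$, and this root is $p^{\kappa-1}$ times the unit root of $F^{(0)}(w(2-\kappa),T)$. Its index $n$ is at least $2$ and is determined by $\mathrm{NP}(w(\kappa))$. By \eqref{equation_leading}, $\nu_n$ is $\Lambda$ times the reduction of $p^{\kappa-1}/\gamma_n(w(\kappa))$. The relations for $\nu_j\nu_{j+1}$ now give the required formula for every index, except for the index $1$ when $N_1=0$. In that case $b \equiv 0$, $g_1=1$ and $\nu_1=\Lambda$. The same argument applies to each specialisation, with the same constants and with $\lambda$ in place of $\Lambda$.
\end{proof}

\subsection{Transfer of a pattern}
Let $w \in \mathcal{W}(\KK)$, and let $\Sigma$ be a segment of $\mathrm{NP}(w)$. If $\Sigma$ has length one, we put $B(w,\Sigma)=0$. If $\Sigma$ has centre $j$, we require that $w \neq w_j$ and put $B(w,\Sigma) = v(w-w_j)-2$.

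\begin{definition}
The pair $(w,\Sigma)$ \emph{has a pattern} if there is a pattern of depth at most $B(w,\Sigma)$, lying on the circle given by the slope of $\Sigma$, with the following property. For every $C$ and every ghost family over $C$ with a parameter $\Lambda$, the roots at $w$ with index in $\Sigma$ have type $\Lambda$.
\end{definition}

Let $(L_0,L]$ be an edge of $\Delta_j$ with slope $\delta$. For an admissible point $w$, let $\mathcal{Z}(w)$ be the multiset of the $ut_\iota$, where $t_\iota$ runs through the zeros of $P_L$ with $v(Y)=0$. If $\beta<\delta$, then by Lemma \ref{lemma_slopes} the sets
\[
\Sigma^- = (j-L,j-L_0], \qquad \Sigma^+ = (j+L_0,j+L]
\]
are segments of $\mathrm{NP}(w)$, and $\mathcal{Z}(w)$ consists of the roots that they index.

\begin{lemma}
\label{lemma_transfer}
Let $w^\circ$ be generic at distance $\delta-L/4$ from $w_j$. Let $\Sigma$ be one of $\Sigma^\pm$, and suppose that $(w^\circ,\Sigma)$ has a pattern. Then there is a pattern $\mathcal{Y}$ on the circle $\{v(Y)=0\}$, of depth at most $B(w^\circ,\Sigma) \leq \delta-2$, with the following property. For every admissible $w \in \KK$ and every ghost family with a parameter $\Lambda$, the multiset $\mathcal{Z}(w)$ has type $\Lambda$ for $\varphi_w^*\mathcal{Y}$, where $\varphi_w$ is the map $\alpha \mapsto Y$ at $w$.
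\end{lemma}
\begin{proof}
Put $h = L-L_0$ and $B = B(w^\circ,\Sigma)$. We first check that
\begin{equation}
\label{equation_precision}
hB<L/4, \qquad B \leq \delta-2 .
\end{equation}
This is clear if $h=1$. Otherwise $\Sigma$ has a centre $j'$ with $0<|j'-j|<L$. The number $\beta' = v(w^\circ-w_{j'}) = v(w_j-w_{j'})$ is an integer, and $\beta' \leq r_L<\delta$. We have $L>p^{\beta'-1}$, and $\beta' \geq \delta_{j',h/2} \geq h/2+1$. Hence $hB \leq 2\beta'(\beta'-2)<11^{\beta'-1}/4<L/4$.

The point $w^\circ$ is admissible. By Lemma \ref{lemma_pullback}, the map $\varphi_{w^\circ}$ carries the pattern of $(w^\circ,\Sigma)$ to a pattern $\mathcal{Y}$ of depth at most $B$. Let $E$ be a cell of $\mathcal{Y}$ at a point $\xi$, and let $E^\circ$ and $\xi^\circ$ be the corresponding cell and point for $(w^\circ,\Sigma)$. For $t$ on the circle of $\Sigma$, Proposition \ref{proposition_factorisation}(1) gives
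\[
v(S^{-L}P_L(w^\circ,t)) = \sum \left(v(t-t_\iota)-v(t)\right),
\]
where the sum is over the $h$ zeros on this circle. At $\xi^\circ$ each term is at most $B$. By \eqref{equation_precision}, Proposition \ref{proposition_factorisation}(4) and Rouch\'e's theorem, we deduce two facts. The polynomial $Q_0$ has valuation less than $L/4$ at $\xi$, and it has as many zeros in $E$ as there are roots in $E^\circ$. This number is $e(E)$ if $f(E)=\Lambda$, and zero otherwise.

Now let $w$ be admissible, and let $E'$ be a component of $\varphi_w^{-1}(E)$. We apply Proposition \ref{proposition_factorisation}(4) and Rouch\'e's theorem at $w$. They show that the number of elements of $\mathcal{Z}(w)$ in $E'$ is the number of zeros of $Q_0\circ\varphi_w$ in $E'$. If $f(E)=\Lambda$, then this number is $e(E)\deg(E' \rightarrow E) = e(E')$. These numbers add up to $2h$, so they account for the whole of $\mathcal{Z}(w)$.
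\end{proof}

\subsection{Existence of the patterns}

\begin{proposition}
\label{proposition_patterns}
Let $w \in \mathcal{W}(\KK)$, and let $\Sigma$ be a segment of $\mathrm{NP}(w)$. If $\Sigma$ has a centre $j$, assume that $w \neq w_j$. Then $(w,\Sigma)$ has a pattern.
\end{proposition}
\begin{proof}
If $\Sigma=\{n\}$, then we take the point $\xi(0,v(\gamma_n(w)))$ and the function $f = (X/\zeta_n)^{\epsilon_n}$, where $X$ is the reduction of $\alpha/\gamma_n(w)$. This has the required property by \eqref{equation_leading}. We proceed by induction on the length of $\Sigma$.

Let $\Sigma = (j-L,j+L]$ and $\beta = v(w-w_j)$. Then $\delta_L \leq \beta<\delta_{L+1}$, so $L$ is a vertex of $\Delta_j$ and $\beta \geq L+1$. Put
\[
M = 2L(\beta-2)+1, \qquad D = \{w' : v(w'-w)>\beta\}.
\]
If $w_i \in D$, then $\beta = v(w_i-w_j)$ is an integer and $|i-j| \geq p^{\beta-1}>L$. For such $i$ we put $\theta_i = \delta_{i,|i-j|-L+1}$, which is finite for only finitely many $i$. The range of $i$ at a point $w'$ contains an endpoint of $[j-L,j+L]$ exactly when $\theta_i$ is finite and $v(w'-w_i) \geq \theta_i$. The ranges of the $i$ with $w_i \notin D$ are constant on $D$. Hence $\Sigma$ is a segment at every point of
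\[
D \setminus \bigcup_{\theta_i<\infty}\{w' : v(w'-w_i) \geq \theta_i\}.
\]
This set contains $w$, and $u$ is invertible on it. By Lemma \ref{lemma_slopes}(2), the slope of $\Sigma$ there is $v(u)$. We call $i$ \emph{close} to $w$ if $w_i \in D$ and $v(w-w_i)>\theta_i-M$. For fixed $\Sigma$ we use a second induction, on the number of close $i$.

\emph{Reduction to a generic point.} Let $\beta_1$ be the largest of $\beta$ and the numbers $v(w-w_i)$ with $i$ close. Let $w'$ be generic at distance $\beta_1+M$ from $w$. No $w_i$ in the disc $\{v(\,\cdot-w)>\beta_1\}$ is close, so for these $i$ both $v(w-w_i)$ and $v(w'-w_i)$ are at most $\theta_i-M$. We apply Lemma \ref{lemma_holes}(1) on this disc to the slope factor of $\Sigma$, written as a monic polynomial in $t=\alpha/u$. Its values at $w$ and at $w'$ are congruent modulo $p^M$. Suppose that $(w',\Sigma)$ has a pattern. At each point $\xi$ of this pattern, the slope factor at $w'$ has valuation at most $2L(\beta-2)<M$. By Rouch\'e's theorem, multiplication by $u(w)/u(w')$ then gives a pattern for $(w,\Sigma)$. It therefore suffices to treat $w'$.

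\emph{The case where no $i$ is close.} Here $v(w'-w_i) \leq \beta+M \leq 2\beta^2$ for all $i$, so $w'$ is admissible for every edge of $\Delta_j$ contained in $(0,L]$. By Proposition \ref{proposition_factorisation}(1) and (3), the roots with index in $\Sigma$ are the union of the multisets $\mathcal{Z}(w')$ attached to these edges. For each edge the segment $\Sigma^+$ is shorter than $\Sigma$, so the first induction hypothesis allows us to apply Lemma \ref{lemma_transfer}. For an edge of slope $\delta$ we obtain, by Lemma \ref{lemma_pullback}, a pattern on the circle $\{v(t)=0\}$ of depth at most
\[
(\delta-2)+(\beta-\delta) = \beta-2 .
\]
On its cells $v(t-t^{-1}) = \beta-\delta$, so the cells coming from different edges are disjoint. The union of these patterns is a pattern for $(w',\Sigma)$.

\emph{The case where some $i$ is close.} Choose a close $i$ with $v(w-w_i)=\beta_1$. Let $(L_0,L_1]$ be the edge of $\Delta_i$ that contains $|i-j|-L+1$. Its slope is $\theta_i$. Since $\beta \geq 2$ is an integer and $L \leq \beta-1$, we have
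\[
L_1 \geq 11^{\beta-1}-\beta+2 \geq 4M, \qquad \theta_i-L_1/4>L_1>\beta .
\]
Hence $\theta_i-L_1/4<v(w'-w_i)=\beta_1<\theta_i$, and $v(w'-w_{i'}) \leq \beta_1+M \leq 2\beta_1^2$ for all $i'$. Thus $w'$ is admissible for this edge of $\Delta_i$. One of the two segments $\Sigma^\pm$ of the edge contains the index $j+L$ if $i>j$, or the index $j-L+1$ if $i<j$. This segment is therefore $\Sigma$.

Let $w^\circ$ be generic at distance $\theta_i-L_1/4$ from $w_i$. Then $\Sigma$ is a segment of $\mathrm{NP}(w^\circ)$, the point $w^\circ$ lies in $D$, and for all $i'$
\[
v(w^\circ-w_{i'}) = \min(\theta_i-L_1/4,\ v(w-w_{i'})).
\]
So $w^\circ$ has the same $\beta$, $M$ and $D$ as $w$. Every index that is close to $w^\circ$ is close to $w$, and $i$ is not close to $w^\circ$. By the second induction hypothesis, $(w^\circ,\Sigma)$ has a pattern. Lemma \ref{lemma_transfer} and the second case of Lemma \ref{lemma_pullback} now give a pattern of depth at most $\beta-2$ for $(w',\Sigma)$.
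\end{proof}

\begin{remark}
The simplest repeated slope is a segment $(j-1,j+1]$. If $v(w-w_j)>\delta_{j,1}$, then its pattern consists of two points, near $t=1$ and $t=-1$, each with a map of degree one. If $v(w-w_j)=\delta_{j,1}$, then it consists of a single point, with a map of the form $f = \zeta\,(t-t^{-1})^{\pm1}$.
\end{remark}

\section{The components}
\label{section_components}

\subsection{The morphism $f_k$}
Let $k \geq 2$ with $k \equiv a+2b+2 \pmod{p-1}$ and $\mu_k>0$. Then $k=k_j$ for some $j$. By Lemma \ref{lemma_slopes}, or by Lemma \ref{lemma_classical}(3) if $N_j=0$, the integer $d_j=\mu_k$ is a vertex of $\mathrm{NP}(w_j)$, and the first $d_j$ slopes are less than $(k-2)/2$. By Lemma \ref{lemma_classical}(1) and (2), the eigenvalues of $T_p$ in weight $k$ are the numbers
\[
\alpha_n+p^{k-1}/\alpha_n, \qquad 1 \leq n \leq d_j,
\]
where the $\alpha_n$ are the roots at $w_j$.

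No segment contained in $(0,d_j]$ has centre $j$, so Proposition \ref{proposition_patterns} provides a pattern for each of them. These patterns lie on different circles, and so their union is a pattern. The map $\alpha \mapsto \alpha+p^{k-1}/\alpha$ is an isometric automorphism of $\{v(\alpha)<(k-1)/2\}$. It carries the union to a pattern $\mathcal{P}_k$, which does not depend upon $\lambda$. We define
\[
\Gamma_k = \coprod_{(\xi,f) \in \mathcal{P}_k} \mathbf{P}^1_{\kk}, \qquad f_k = \coprod_{(\xi,f) \in \mathcal{P}_k} f : \Gamma_k \rightarrow \mathbf{P}^1_{\kk}.
\]
A point $y \in \Gamma_k(\fpbar)$ with $f_k(y) \neq 0,\infty$ determines a cell $E_y$, which is an open disc, and a ramification index $e_y$.

\begin{lemma}
\label{lemma_eigenvalues}
Let $H \in \OO[[x]][T]$ be the characteristic polynomial of $T_p$ on the spherical forms of weight $k$ of $\widetilde{H}_\lambda$. The zeros of each specialisation of $H$ have type $\lambda$ for $\mathcal{P}_k$. The zeros of $H$ in $C_x$ have type $\Lambda$ for $\mathcal{P}_k$, where $\Lambda-\lambda$ is a uniformizer of $\mathbf{F}[[x]]$. In particular $f_k$ has degree $\mu_k$.
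\end{lemma}
\begin{proof}
This follows from the construction of $\mathcal{P}_k$ and Lemma \ref{lemma_parameter}.
\end{proof}

\subsection{Description of the components}

\begin{theorem}
\label{theorem_main}
Let $p \geq 11$ and $2 \leq a \leq p-5$. Let $k$ be as above, and let $\lambda \in \fpbar^\times$. For $\OO$ sufficiently large, there is a bijection $y \mapsto \mathrm{Spec}\,Z_y$ from $f_k^{-1}(\lambda)$ to the set of irreducible components of $\mathrm{Spec}\,R^k_\lambda$ with the following properties.
\begin{enumerate}
\item The normalisation of $Z_y$ is a power series ring $\OO[[X]]$, and $a_p$ maps the generic fibre of $Z_y$ isomorphically onto the open disc $E_y$.
\item The multiplicity of $Z_y$ is $e_y$, which is a power of two. The ring $Z_y$ is formally smooth if and only if $e_y=1$.
\item If $\lambda$ is not a critical value of $f_k$, then $R^k_\lambda$ has exactly $\mu_k$ components, all formally smooth. There are fewer than $2\mu_k$ critical values, and the degree of each over $\mathbf{F}_p$ is a power of two.
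\end{enumerate}
\end{theorem}
\begin{proof}
We take $\OO$ so large that the components are geometrically irreducible, and that its fraction field contains a point of each $E_y$ and the numbers $p^\rho$ occurring in $\mathcal{P}_k$. Let $\mathcal{K}$ be the fraction field of $\OO[[x]]$. By Theorem \ref{theorem_paskunas}, the ring $R^k_\lambda$ is finite and torsion-free over $\OO[[x]]$. The morphism $f_k$ is separable and $\Lambda$ is transcendental, so $H$ has distinct zeros by Lemma \ref{lemma_eigenvalues}. As $R^k_\lambda$ acts faithfully and commutes with $T_p=a_p$, we obtain
\[
R^k_\lambda \otimes_{\OO[[x]]} \mathcal{K} = \mathcal{K}[T]/(H).
\]
Thus the components $\mathrm{Spec}\,Z$ correspond to the monic irreducible factors $H_Z$ of $H$, and the rank of $Z$ over $\OO[[x]]$ is the degree of $H_Z$. The values of $a_p$ on the generic fibre of $Z$ are the zeros of the specialisations of $H_Z$.

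By Lemma \ref{lemma_eigenvalues}, these values lie in the finitely many disjoint open discs $E_y$ with $f_k(y)=\lambda$. The image of a connected affinoid under $a_p$ is a point or a connected affinoid. Such a set is covered by finitely many disjoint open discs only if it lies in one of them. Since the generic fibre of $Z$ is geometrically connected, it maps into a single $E_y$. Let $H_y$ be the product of the $H_Z$ over the components that map into $E_y$. By specialising $x$, we see that $H_y$ has degree $e_y$.

Let $E_y = \{v(\alpha-c)>\rho\}$, and write $H_y$ as a monic polynomial in $X = (T-c)/p^\rho$. The zeros of every specialisation have positive valuation, so the lower coefficients lie in the maximal ideal of $\OO[[x]]$. Let $X_0 \in C_x$ be a zero of $H_y$, and let $\overline{X}_0$ be its reduction. Then $\overline{X}_0$ has positive $x$-adic order. It is not zero, because the cell $E_y$ has $f_k(y) \neq \Lambda$ and so contains no zero of $H$. Hence $\overline{X}_0$ is transcendental over $\mathbf{F}_p$, and the direction that it defines is a cell. This cell contains a zero of $H$, so $f_k(\overline{X}_0)=\Lambda$. The function $f_k-\lambda$ vanishes to order $e_y$ at $X=0$, and $\Lambda-\lambda$ has order one. Therefore $\overline{X}_0$ has order $1/e_y$.

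It follows that $H_y$ is an Eisenstein polynomial modulo $\varpi$. We can thus solve the equation $H_y=0$ for $x$, and
\[
\OO[[x]][X]/(H_y) \simeq \OO[[X]].
\]
In particular $H_y$ is irreducible, so exactly one component $\mathrm{Spec}\,Z_y$ maps into $E_y$, and $\OO[[X]]$ is the normalisation of $Z_y$. Since the generic fibre is smooth, this proves (1).

To compute the multiplicities we compare sums, as in \cite[\S2]{BBL}. The multiplicity of $Z_y$ is at most the multiplicity of $Z_y/\varpi$ with respect to the ideal $(x)$, which is the rank $e_y$. By Theorem \ref{theorem_BM}, both quantities add up to $\mu_k$, so they are equal. A ramification index of a composite of maps of degree at most two is a power of two. If $e_y=1$, then $Z_y=\OO[[x]]$, and conversely a formally smooth ring has multiplicity one. This proves (2).

The first assertion of (3) follows from (2), and the bound on the number of critical values follows from the Riemann--Hurwitz formula. The field $\kk$ is closed under square roots, so the critical values of a map of degree two over $\kk$ lie in $\mathbf{P}^1(\kk)$. The same is then true of $f_k$, and every element of $\kk$ has degree a power of two over $\mathbf{F}_p$.
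\end{proof}

\end{document}
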